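\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{subsection}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{propo}[theor]{Proposition}
\newtheorem{corol}[theor]{Corollary}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ro}[1]{\mathsf{#1}}
\newcommand{\sg}[1]{\mathtt{#1}}

\begin{document}

\title{Virtual specialness and gliding labels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Special cube complexes are those admitting a local isometry to the Salvetti complex of a right-angled Artin group. We prove that no algorithm decides whether a finite nonpositively curved square complex has a special finite cover. This settles the recognition problem studied by Bridson and Wilton. From a finite set of Wang tiles we construct a square complex which is virtually special if the tiles do not tile the plane, and whose fundamental group is not residually finite if they do. Hence residual finiteness and linearity are also undecidable for the fundamental groups of such complexes. The construction imposes admissibility conditions on labels gliding in an elementary abelian $2$-group.
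\end{abstract}
\maketitle

\section{Introduction}

A compact nonpositively curved cube complex is \emph{special} if it admits a local isometry to the Salvetti complex of a right-angled Artin group. It is \emph{virtually special} if it has a special finite cover. These notions are due to Haglund and Wise \cite{HW}, who showed that the fundamental group of a virtually special complex embeds in $GL_n(\ZZ)$ for some $n$ and is therefore residually finite. By Agol's theorem \cite{Ag}, every compact nonpositively curved cube complex with hyperbolic fundamental group is virtually special. Without hyperbolicity this fails already for square complexes, see \cite{Wi}, \cite{BM}.

Specialness of a finite complex can be checked by inspecting its hyperplanes. A search through the finite covers therefore stops if the complex is virtually special. The \emph{recognition problem} asks for an algorithm which also stops in the opposite case. Bridson and Wilton proved that one cannot decide whether a finite nonpositively curved square complex has a non-trivial connected finite cover \cite{BW1}. They also proved that one cannot decide whether the self-osculations of one given hyperplane disappear in a finite cover \cite{BW2}. Neither result settles the recognition problem, which is left open in \cite{BW2}.

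We show that the algorithm does not exist. With every finite set $\T$ of Wang tiles we associate, effectively, a finite nonpositively curved square complex $X_\T$ with one vertex. Our main result, Theorem~\ref{main}, is the following alternative: \emph{if $\T$ does not tile the plane, then $X_\T$ is virtually special; if $\T$ tiles the plane, then $\pi_1(X_\T)$ is not residually finite.} By Berger's theorem \cite{Be}, the two cases cannot be told apart algorithmically. Thus virtual specialness, residual finiteness, and linearity are all undecidable for finite nonpositively curved square complexes. The dimension is the lowest possible, because graphs are virtually special.

The connection between Wang tiles and square complexes goes back to Wise and to Kari and Papasoglu \cite{KP}. A set of tiles defines a nonpositively curved complex when every tile is determined by any two adjacent sides, and Lukkarila \cite{Lu} proved that the domino problem is undecidable for such sets. This does not suffice for our purpose. A flat rectangle in the complex may contain reflected tiles, and such rectangles may abound even if the tiles do not tile the plane. Our main task is to control them.

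The construction has a parallel in Turaev's work on dimers \cite{Tu}. He first builds a large cube complex from commuting translations, called glides, in an elementary abelian $2$-group of labelings. Perfect matchings enter only at the second step, as the admissible labelings spanning a subcomplex. Each edge has a type, namely its glide. Opposite sides of a square have the same type, and this gives a map to a Salvetti complex. Our construction has two similar steps, but the translation performed at a square may depend on the labels which meet there. Nonpositive curvature remains automatic, but the types are lost. The undecidable question is whether they can be restored in a finite cover.

Our gliding rule is linear in characteristic $2$, and the Frobenius map makes it self-similar, as in Ledrappier's example \cite{Le}. For related linear automata, see \cite{SS}. We use self-similarity to let each level of a hierarchy verify the next one, in the manner of Robinson \cite{Ro} and of Durand, Romashchenko, and Shen \cite{DRS}. Data are read and then erased by a second reading, as in Bennett's reversible computations \cite{Ben}. Special covers are supplied by a theorem of Huang and Wise \cite{HuW}, and the failure of residual finiteness comes from Wise's doubling trick \cite{Wi}.

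Sections \ref{tiles}--\ref{types} are general. They introduce tile systems and registers (Section~\ref{tiles}), give a criterion for virtual specialness (Section~\ref{narrow}), and give an obstruction to residual finiteness (Section~\ref{types}). We then study the gliding rule (Section~\ref{glide}) and build one fixed self-similar system (Section~\ref{self}). Wang tiles appear only in Section~\ref{recog}.

\section{Tile systems}\label{tiles}

\subsection{Tiles and square complexes}\label{complex}
A \emph{tile system} $\Lambda$ consists of finite sets of \emph{tiles}, \emph{vertical colors}, and \emph{horizontal colors}. Each tile $\tau$ has vertical colors $W(\tau)$, $E(\tau)$ on its left and right sides and horizontal colors $S(\tau)$, $N(\tau)$ on its bottom and top sides. The system is \emph{deterministic} if the four maps
$$(W,S),\quad (W,N),\quad (E,S),\quad (E,N)$$
from tiles to pairs of colors are injective. It is \emph{complete} if they are bijective.

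The square complex $X(\Lambda)$ has one vertex, an oriented loop for each color, and a square for each tile $\tau$, giving the relation $S(\tau)E(\tau)=W(\tau)N(\tau)$. The link of the vertex is a bipartite graph. If $\Lambda$ is deterministic, then the link has no multiple edges, so that $X(\Lambda)$ is nonpositively curved.

In this case $X(\Lambda)$ is a graph of spaces. Its only vertex space is the wedge of the horizontal loops. Its edge spaces are the components of the graph whose vertices are the vertical colors and whose edges are the tiles. The attaching maps $S$ and $N$ are immersions. In particular, the horizontal colors freely generate a subgroup $H$ of $\pi_1(X(\Lambda))$.

\subsection{Rectangles}
A \emph{rectangle} over $\Lambda$ is a finite rectangular array of tiles in which every column and every row has a sign. The tiles of a negative column are reflected so that their left and right sides are exchanged. The tiles of a negative row are reflected so that their top and bottom sides are exchanged. After these reflections, abutting sides must have equal colors. Every \emph{horizontal line} of the array reads a word in the horizontal colors, whose exponents are the signs of the columns. The same applies to vertical lines. A rectangle is \emph{straight} if all signs are positive.

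Two consecutive columns \emph{cancel} if they have opposite signs and the same tiles. For deterministic $\Lambda$, this happens as soon as their letters cancel on one horizontal line, in particular as soon as they have opposite signs and the same tile in one row. Cancelling rows are defined similarly. A rectangle is \emph{reduced} if it has no cancelling columns or rows. If $\Lambda$ is complete, then any horizontal word and any vertical word are the bottom and the left side of a unique rectangle.

\subsection{Registers}
Let $\Lambda$ be complete. A \emph{register} $\E$ over $\Lambda$ consists of a finite set $A$ of \emph{row values}, a finite set $B$ of \emph{column values}, and, for each tile $\tau$,
\begin{itemize}
\item[--] a permutation $\alpha_\tau$ of $A$ and a permutation $\beta_\tau$ of $B$;
\item[--] a set $\E_\tau\subset A\times B$ of \emph{admissible} pairs.
\end{itemize}
It defines a tile system $\Lambda_\E$ whose tiles are the triples $(\tau,a,b)$ with $(a,b)\in\E_\tau$. The left, right, bottom, and top colors of such a tile are
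$$(W(\tau),a),\quad (E(\tau),\alpha_\tau a),\quad (S(\tau),b),\quad (N(\tau),\beta_\tau b).$$
The system $\Lambda_\E$ is deterministic, whatever the admissible pairs are. Thus $X(\Lambda_\E)$ is nonpositively curved.

A \emph{labeling} of a rectangle over $\Lambda$ by $\E$ is a lift of this rectangle to $\Lambda_\E$. The product of registers is defined coordinatewise, so that a labeling by the product is a labeling by each factor. A register is \emph{constant} if all its permutations are trivial. A labeling by a constant register assigns one value to each row and one value to each column.

\begin{lemma}\label{cancel}
Deleting two cancelling columns or rows from a labeled rectangle over $\Lambda$ gives a labeled rectangle.
\end{lemma}

\begin{proof}
In each row, two cancelling columns apply mutually inverse permutations to the row value. Hence their outer sides have the same colors in $\Lambda_\E$. Rows are treated in the same way.
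\end{proof}

\subsection{Examples}\label{exam}
1. If $\Lambda$ has one tile, then a constant register is a bipartite graph on $A\amalg B$, and $X(\Lambda_\E)$ is the Salvetti complex of this graph. Here the admissible pairs play the part of the independent glides of \cite{Tu}.

2. The \emph{double} $2\Lambda'$ of a tile system $\Lambda'$ has the same vertical colors as $\Lambda'$, two copies $e_0,e_1$ of each horizontal color $e$, and two copies of each tile, one for each subscript. The double of $\Lambda_\E$ is obtained by multiplying $\E$ by the constant register with one row value and two column values, both pairs being always admissible.

\section{Narrow registers}\label{narrow}

\subsection{Finite stature}
Let $G$ be the fundamental group of a graph of groups with one vertex group $H$. Following Huang and Wise, $G$ has \emph{finite stature} with respect to $H$ if the infinite subgroups of the form $H\cap\bigcap_i g_iHg_i^{-1}$, for arbitrary families $g_i\in G$, fall into finitely many $H$-conjugacy classes. We use the following case of their theorem.

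\begin{theor}[\cite{HuW}]\label{stature}
Let a compact nonpositively curved cube complex $X$ split as a graph of nonpositively curved cube complexes, the attaching maps being local isometries. Suppose that there is one vertex space and that its fundamental group $H$ is hyperbolic. If $\pi_1(X)$ has finite stature with respect to $H$, then $X$ is virtually special.
\end{theor}

We call a register $\E$ over a complete system $\Lambda$ \emph{narrow} if there is an integer $R$ such that every reduced rectangle over $\Lambda$ admitting a labeling has at most $R$ rows or at most $R$ columns. Note that the rectangle is required to be reduced over $\Lambda$, and not merely over $\Lambda_\E$.

\begin{theor}\label{special}
If $\E$ is narrow, then $X(\Lambda_\E)$ is virtually special.
\end{theor}

We prove this in Section~\ref{proofspecial}, after a counting lemma.

\subsection{Opposite sides}

\begin{lemma}\label{count}
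If $\E$ is narrow, then there is a number $C$ such that, for every vertical word $q$, the rectangles over $\Lambda_\E$ with left side $q$ have at most $C$ different right sides.
\end{lemma}

\begin{proof}
Let $F_h$ and $F_v$ be the free groups on the horizontal and the vertical colors of $\Lambda$. For a horizontal or vertical word $p$ over $\Lambda_\E$, let $\bar p$ be its image in $F_h$ or $F_v$, and let $|\bar p|$ be the reduced length of this image. By Lemma~\ref{cancel}, a rectangle over $\Lambda_\E$ with bottom side $p$ and left side $q$ satisfies
\begin{equation}\label{min}
\min(|\bar p|,|\bar q|)\leq R.
\end{equation}
Its right side depends only on $q$ and $\bar p$. Indeed, the permutations of the row values depend only on the underlying tiles of $\Lambda$, and cancelling columns have no effect. Denote this right side by $q\cdot\bar p$. Ignoring admissibility, we define $q\cdot\gamma$ in the same way for all $\gamma\in F_h$.

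Suppose that $q$ has an initial segment $q'$ with $|\bar q'|>R$. Applying \eqref{min} to the corresponding lower part of the rectangle gives $|\bar p|\leq R$. So the number of right sides is at most the size of the ball of radius $R$ in $F_h$.

Otherwise, write $q=q_1\cdots q_n$, where the $q_k$ are letters, and let $s_k\in F_v$ be the image of $q_1\cdots q_{k-1}$. Then $|s_k|\leq R$ for all $k$. For $\gamma\in F_h$ and $s\in F_v$, let $\gamma^s\in F_h$ be the top side of the rectangle over $\Lambda$ with bottom side $\gamma$ and left side $s$. The $k$-th letter of $q\cdot\gamma$ is $q_k\cdot\gamma^{s_k}$. Hence $q\cdot\gamma$ is determined by $q$ and the function
$$(s,z)\mapsto z\cdot\gamma^s,$$
where $|s|\leq R$ and $z$ is a letter. The domain and the target of this function are finite sets independent of $q$. This bounds the number of right sides.
\end{proof}

\subsection{Proof of Theorem~\ref{special}}\label{proofspecial}
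Set $X=X(\Lambda_\E)$, and let $H$ be the free group of Section~\ref{complex}. For a vertical word $q$, form a graph whose vertices are $q$ and the right sides of the rectangles with left side $q$. Its edges are the positive columns joining these words, each marked with its bottom color. Let $H_q\subset H$ be the group of words read along the loops based at $q$. For the empty word, set $H_q=H$.

This graph has at most $C+1$ vertices, and at most one edge with a given mark leaves each vertex. Consequently, there are only finitely many subgroups $H_q$, and they have only finitely many intersections.

Consider an infinite group $P=H\cap\bigcap_i g_iHg_i^{-1}$. The universal cover of $X$ is a tree of spaces, in which horizontal trees are joined by strips of the form $(\text{tree})\times[0,1]$. Let $Y$ be the horizontal tree with stabilizer $H$, and let $o\in Y$ be the base vertex. Pick $p\in P\setminus\{1\}$. Conjugating $P$ by an element of $H$, we may assume that the axis of $p$ in $Y$ contains $o$.

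The element $p$ preserves every strip and every horizontal tree between $Y$ and $g_iY$. Its axis in such a strip joins its axes in the two adjacent horizontal trees. So there is a vertical edge path from $o$ to $g_iY$ crossing exactly these strips. Let $q_i$ be its word.

If $h\in H$ preserves $g_iY$, then it preserves each of these strips. The path from $o$ to $ho$ can then be pushed across the strips one at a time, sweeping out a rectangle with both vertical sides equal to $q_i$. Conversely, such a rectangle shows that $h$ preserves $g_iY$. Therefore $H\cap g_iHg_i^{-1}=H_{q_i}$ and $P=\bigcap_iH_{q_i}$. Thus $\pi_1(X)$ has finite stature, and Theorem~\ref{stature} applies. \qed

\section{Types}\label{types}

\subsection{An obstruction to residual finiteness}
In a glide complex, parallel edges have the same type, and an edge can be recovered from its type and its initial vertex, see \cite{Tu}. A suitable finite quotient of the fundamental group of a double provides types with the same two properties. This leads to the following form of Wise's argument \cite{Wi}.

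\begin{theor}\label{nonrf}
Let $\Lambda'$ be a deterministic tile system. Suppose that there is no upper bound on the number of distinct words read on the horizontal lines of a straight rectangle over $\Lambda'$. Then $G=\pi_1(X(2\Lambda'))$ is not residually finite.
\end{theor}

\begin{proof}
For a horizontal color $e$ of $\Lambda'$, set $\gamma_e=e_0e_1^{-1}\in G$. These elements are pairwise distinct by Section~\ref{complex}. The two copies of a tile $\tau$ give
\begin{equation}\label{conj}
\gamma_{S(\tau)}=W(\tau)\,\gamma_{N(\tau)}\,W(\tau)^{-1}.
\end{equation}
If $G$ is residually finite, then there is a homomorphism $\theta$ from $G$ to a finite group $Q$ such that the $\theta(\gamma_e)$ are pairwise distinct.

Take a straight rectangle over $\Lambda'$ and lift it to $2\Lambda'$ using the subscript $0$ throughout. For a vertex $v$ of its grid, let $\theta_v\in Q$ be the image of an edge path from the lower left corner to $v$. Define the \emph{type} of a horizontal edge with color $e$ and left end $v$ to be $\theta_v\,\theta(\gamma_e)\,\theta_v^{-1}$. By \eqref{conj}, all horizontal edges of a column have the same type.

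The type and $\theta_v$ determine $e$, and hence the element of $Q$ assigned to the next vertex. So, within this rectangle, the word on a horizontal line is determined by the element of $Q$ at its left end. There are at most $|Q|$ such words, contrary to the assumption.
\end{proof}

\section{Gliding labels}\label{glide}

\subsection{The gliding rule}
Let $\FF$ be the field with four elements. Fix $\lambda\in\FF\setminus\{0,1\}$ and set $a=1+\lambda$. For a finite $\FF$-vector space $U$, let $\Gamma(U)$ be the tile system whose colors of either kind are the elements of $U$ and whose tiles are the pairs $u=(h,v)\in U^2$, with
$$W(u)=h,\qquad S(u)=v,\qquad E(u)=h+\lambda(h+v),\qquad N(u)=v+\lambda(h+v).$$
Thus both labels glide by the same vector. The matrix $\left(\begin{smallmatrix}a&\lambda\\ \lambda&a\end{smallmatrix}\right)$ of this rule has non-zero entries and determinant $1$, so $\Gamma(U)$ is complete. The rule is symmetric in rows and columns.

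In this section all rectangles are straight. Those of a given size form a vector space. Columns and rows are numbered from $0$, starting at the lower left corner.

Let $U=\FF$. Encode a horizontal line by its generating series in a variable $t$, and set $g(t)=(a+t)/(1+at)$. In a row with left label $h$ and bottom $v(t)$, the vertical labels have generating series $(h+\lambda tv(t))/(1+at)$. So the top of this row is $g\,v(t)+\lambda h/(1+at)$. By induction, a rectangle with $n$ rows, left labels $\eta_0,\dots,\eta_{n-1}$, and bottom $v(t)$ has top
\begin{equation}\label{top}
g^n\,v(t)+\frac{\lambda}{1+at}\sum_{k=0}^{n-1}\eta_k\,g^{n-1-k},
\end{equation}
truncated at the width of the rectangle.

\begin{lemma}\label{join}
The bottom and the top of a rectangle over $\Gamma(\FF)$ with $k$ columns and at least $k$ rows can be prescribed arbitrarily. The same holds for the left and right sides of a rectangle with $k$ rows and at least $k$ columns.
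\end{lemma}

\begin{proof}
Since $g-a=\lambda^2t/(1+at)$, the powers $1,g,\dots,g^{k-1}$ span $\FF[t]/(t^k)$. Now use \eqref{top} and symmetry.
\end{proof}

\subsection{Blocks}
Let $M$ be a power of $4$. For $\eta\in\FF^M$, define $\xi\in\FF^M$ by
\begin{equation}\label{xi}
\xi(t)=\sum_{k=0}^{M-1}\xi_kt^k=\sum_{k=0}^{M-1}\eta_k\,(a+t)^{M-1-k}(1+at)^k.
\end{equation}
Since $a^2\neq1$, the polynomials $a+t$ and $1+at$ are linearly independent, and the map $\eta\mapsto\xi$ is bijective. For $u=(h,v)\in\FF^2$, let $B_\eta(u)$ be the $M\times M$ rectangle with left side $h\eta$ and bottom $v\xi$.

\begin{lemma}\label{block}
The right side of $B_\eta(u)$ is $E(u)\eta$, and its top is $N(u)\xi$.
\end{lemma}

\begin{proof}
Extend $B_\eta(u)$ indefinitely to the right with zero bottom labels, and set $s=t^M$. We have $(1+at)^M=1+as$ and $g(t)^M=g(s)$. By \eqref{top} and \eqref{xi}, the top of the extended rectangle is
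$$\xi(t)\Bigl(g(s)v+\frac{\lambda h}{1+as}\Bigr)=\xi(t)\Bigl(N(u)+s\,\frac{\lambda E(u)}{1+as}\Bigr).$$
The equality holds because both expressions in brackets describe the top of one row with left label $h$ and bottom $(v,0,0,\dots)$. The first $M$ coefficients give the claim about the top.

The part added to $B_\eta(u)$ has zero bottom and top $\lambda E(u)\xi(t)/(1+at)^M$. By \eqref{top} and the injectivity of $\eta\mapsto\xi$, its left side is $E(u)\eta$.
\end{proof}

\subsection{Substitutions}
The freedom in the choice of $\eta$ lets a block display prescribed functions of the tile it replaces.

\begin{propo}\label{subst}
For every $m\geq1$ there are integers
$$M,\qquad 0<x_1<\dots<x_m<M-1,\qquad 0<y_1<\dots<y_m<M-1$$
with the following property. Given $U$ and affine maps $\varphi_{ij}:U^2\to U^2$ for $1\leq i,j\leq m$, one can assign to every $u\in U^2$ an $M\times M$ rectangle $\sigma(u)$ over $\Gamma(U)$ so that

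\textup{(a)} the left and right sides of $\sigma(u)$ are the values of one function at $W(u)$ and $E(u)$, and its bottom and top are the values of one function at $S(u)$ and $N(u)$;

\textup{(b)} the tile of $\sigma(u)$ in position $(x_i,y_j)$ is $\varphi_{ij}(u)$;

\textup{(c)} the tile $u$ is determined by the color of any one of its sides together with the tile of $\sigma(u)$ in any given position along that side.
\end{propo}

\begin{proof}
Set $k=2m^2$ and $n=2k+1$. Let $M\geq 2n+2$ be a power of $4$, and set
$$x_i=k+1+2(i-1),\qquad y_j=k+1+2m(j-1).$$
The smallest box containing all positions $(x_i,y_j)$ will be called the \emph{core}. Its width is $2m-1$, its height is at most $k$, and it lies within the first $n$ rows and columns. We begin with $U=\FF$.

Any choice of tiles in the positions $(x_i,y_j)$ extends to the core. Indeed, Lemma~\ref{join} fills the gaps of length one in the rows $y_j$, and then the $2m-1$ rows between $y_j$ and $y_{j+1}$.

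Given $\varepsilon\in\FF$, the core extends further to an $n\times n$ rectangle with zero left side and first bottom label $\varepsilon$. These two conditions determine column $0$. In the rows of the core, join column $0$ to the core through the columns $1,\dots,k$, using Lemma~\ref{join}. Extend these rows to the right arbitrarily, and then extend upwards and downwards with zero left labels. By the same argument, the core extends to an $n\times n$ rectangle with zero bottom and first left label $\varepsilon$.

The first $n$ columns of $B_\eta(0,1)$ depend only on $\xi_0,\dots,\xi_{n-1}$. The first $n$ rows of $B_\eta(1,0)$ depend only on $\eta_0,\dots,\eta_{n-1}$. We claim that
$$\xi_0,\dots,\xi_{n-1},\qquad \eta_0,\dots,\eta_{n-1},\qquad \eta_{M-1},\qquad \xi_{M-1}$$
can be prescribed independently. By \eqref{xi}, this amounts to prescribing the residues of $\xi(t)$ modulo $t^n$, $(1+at)^n$, and $a+t$, together with its coefficient of $t^{M-1}$. The three moduli are pairwise coprime and have total degree $2n+1\leq M-1$, which proves the claim.

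Consequently, for any $\varepsilon\in\FF$ and any linear maps $\psi_{ij}:\FF^2\to\FF^2$, there is $\eta$ such that
$$\xi_0=\xi_{M-1}=\eta_0=\eta_{M-1}=\varepsilon$$
and $B_\eta(u)$ has the tile $\psi_{ij}(u)$ in position $(x_i,y_j)$ for all $u,i,j$.

For general $U$, choose a basis. Then $u\in U^2$ has coordinates $u^\nu\in\FF^2$. Define the $\mu$-th coordinate of $\sigma(u)$ to be
$$\sum_\nu B_{\eta^{\mu\nu}}(u^\nu)+B_{\eta^\mu}(1,1).$$
Here $\eta^{\mu\nu}$ realizes the $(\mu,\nu)$ blocks of the linear parts of the $\varphi_{ij}$, with $\varepsilon=1$ for $\mu=\nu$ and $\varepsilon=0$ otherwise. The vector $\eta^\mu$ realizes linear maps carrying $(1,1)$ to the $\mu$-th coordinates of the $\varphi_{ij}(0)$. This gives (b). All four sides of the tile $(1,1)$ have color $1$, so Lemma~\ref{block} gives (a).

For (c), suppose that $W(u)=W(u')$ and that $\sigma(u)$, $\sigma(u')$ have the same tile somewhere in column $0$. The rectangle $\sigma(u)-\sigma(u')$ has zero left side and a zero tile in column $0$. By determinism, this whole column is zero. Its bottom label is $S(u)-S(u')$, by our choice of $\varepsilon$. Hence $u=u'$. The other three sides are treated in the same way.
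\end{proof}

\section{A self-similar system}\label{self}

We construct a complete system $\Lambda$, a substitution $\sigma$ on $\Lambda$, and two registers which force large reduced rectangles to arise from iterations of $\sigma$. All choices in this section are made once and for all.

\subsection{Signals and roles}\label{roles}
Let $U=\FF^2$, and let $\Sigma=\{\sg b,\sg t,\sg l,\sg g,\sg f\}$ be a set of five \emph{signals}: blank, test, load, gate, and free. A tile of $\Lambda$ is a triple $(c,r,u)$ consisting of a \emph{column signal} $c\in\Sigma$, a \emph{row signal} $r\in\Sigma$, and a \emph{linear part} $u\in U^2$. Its left, right, bottom, and top colors are
$$(r,W(u)),\quad (r,E(u)),\quad (c,S(u)),\quad (c,N(u)).$$
This system is complete. In a rectangle, each column and each row has one signal.

Choose $25$ distinct non-zero vectors $\langle c,r\rangle\in U^2$, where $c,r\in\Sigma$. Choose linearly independent vectors $s_\delta\in U^2$ for $\delta\in\Delta=\{(0,0),(1,0),(0,1)\}$, and set $s_\delta=0$ for $\delta\in\ZZ^2\setminus\Delta$. For $d,d'\in\{0,1\}^2$, the inclusion $2\delta+d'-d\in\Delta$ implies $\delta\in\Delta$. Hence there is a linear map $\psi_{d,d'}:U^2\to U^2$ such that
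\begin{equation}\label{carry}
\psi_{d,d'}(s_\delta)=s_{2\delta+d'-d}\qquad\text{for all }\delta\in\ZZ^2.
\end{equation}

We apply Proposition~\ref{subst} with $m=15$. Give the indices $1,\dots,15$ the following names, called \emph{roles}, in this order:
$$\ro P,\quad \ro T,\quad \ro L_1,\quad \ro G_c\ (c\in\Sigma),\quad \ro L_2,\quad \ro F,\quad \ro D_d\ (d\in\{0,1\}^2),\quad \ro P'.$$
Column $x_i$ and row $y_i$ of a block have the $i$-th role, and we refer to them by this role. The affine maps are as follows, where the role of the column is written first:
$$
\begin{array}{l|l}
\text{roles}&\varphi(u)\\ \hline
(\ro P,\ro P),\ (\ro L_i,\ro G_r),\ (\ro G_c,\ro L_i)&u\\
(\ro T,\ro G_r),\ (\ro G_c,\ro T),\ (\ro F,\ro F)&s_{(0,0)}\\
(\ro G_c,\ro G_r)&\langle c,r\rangle\\
(\ro D_d,\ro D_{d'})&\psi_{d,d'}(u)\\
\text{all other pairs}&0
\end{array}
$$
For a tile $\tau=(c,r,u)$ of $\Lambda$, let $\sigma(\tau)$ be the rectangle $\sigma(u)$ with the following column signals:
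$$
\begin{array}{l|l}
\text{role}&\text{signal}\\ \hline
\ro P,\ \ro P'&c\\
\ro T&\sg t\\
\ro L_1,\ \ro L_2&\sg l\\
\ro G_{c'}&\sg g\text{ if }c'=c,\text{ and }\sg b\text{ otherwise}\\
\ro F&\sg f\\
\ro D_d&\sg f\text{ if }c=\sg f,\text{ and }\sg b\text{ otherwise}\\
\text{no role}&\sg b
\end{array}
$$
The row signals are obtained from $r$ by the same table. Note that the tile $(\ro P,\ro P)$ of $\sigma(\tau)$ is $\tau$ itself. By Proposition~\ref{subst}(a), replacing every tile $\tau$ of a straight rectangle $\rho$ by $\sigma(\tau)$ gives a straight rectangle $\sigma(\rho)$.

\subsection{The position register}
Set $I=\{x_1,x_1+1,\dots,x_{15}\}$ and $J=\{y_1,y_1+1,\dots,y_{15}\}$. We define an auxiliary tile system $K$. For $\tau=(c,r,u)$ and $0\leq x,y<M$, it has a tile $[\tau;x,y]$ which consists of the data
$$x,\quad y,\quad u,\quad c\ \text{ if }x\in I,\quad r\ \text{ if }y\in J.$$
These data determine the tile of $\sigma(\tau)$ in position $(x,y)$, which we call the \emph{image} of $[\tau;x,y]$.

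For $0<x<M$, the right side of $[\tau;x-1,y]$ and the left side of $[\tau;x,y]$ have the color
$$(x,\ y,\ u,\ c\text{ if }\{x-1,x\}\subset I,\ r\text{ if }y\in J).$$
The left side of $[\tau;0,y]$ has the color $(0,y,W(u),r\text{ if }y\in J)$. The right side of $[\tau;M-1,y]$ has the color $(0,y,E(u),r\text{ if }y\in J)$. Horizontal colors are defined symmetrically.

\begin{lemma}\label{side}
A tile of $K$ is determined by the color of its left side unless $x\in\{0,x_1\}$, and by the color of its right side unless $x\in\{x_{15},M-1\}$. The analogous statements hold for the other two sides. In all cases, a tile is determined by its image together with the color of any one side.
\end{lemma}

\begin{proof}
The first two assertions follow from the definitions. If $x=x_1$ or $x=x_{15}$, then only $c$ may be missing from the color. It is the column signal of the image, because the column has role $\ro P$ or $\ro P'$. If $x=0$ or $x=M-1$, then only $u$ may be missing, and Proposition~\ref{subst}(c) recovers it.
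\end{proof}

We turn $K$ into a register over $\Lambda$, the \emph{position register}. Its row and column values are the vertical and horizontal colors of $K$. Given a tile $\tau$ of $\Lambda$, let $\kappa$ run over the tiles of $K$ with image $\tau$. By Lemma~\ref{side}, the assignments $W(\kappa)\mapsto E(\kappa)$ and $S(\kappa)\mapsto N(\kappa)$ are partial bijections. Extend them to permutations $\alpha_\tau$ and $\beta_\tau$, and declare the pairs $(W(\kappa),S(\kappa))$ admissible. A labeling of a rectangle $\rho$ by this register is the same as a rectangle over $K$ with image $\rho$.

\subsection{The wire register}
The second register carries the position labels of the higher levels of the hierarchy. Its row values are the pairs $(w,b)$, where $w$ is a vertical color of $K$ and $b\in U^2$. Its column values are the pairs $(w',b')$, where $w'$ is a horizontal color of $K$ and $b'\in U^2$. There are three kinds of \emph{active} tiles $(c,r,u)$, all with $u\neq0$.

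(1) \emph{Loads.} If $(c,r)=(\sg l,\sg g)$, then $b$ glides to $b+u$. If $(c,r)=(\sg g,\sg l)$, then $b'$ glides to $b'+u$.

(2) \emph{Tests.} If $(c,r)=(\sg t,\sg g)$, then admissibility means $b=0$. If $(c,r)=(\sg g,\sg t)$, then it means $b'=0$.

(3) \emph{Gates.} If $(c,r)=(\sg g,\sg g)$ and $u=\langle c',r'\rangle$, then
$$(w,b)\mapsto(\alpha_{(c',r',b)}\,w,\ b),\qquad (w',b')\mapsto(\beta_{(c',r',b')}\,w',\ b').$$
Admissibility means that $b=b'$ and that $(w,w')$ is admissible for the position register at the tile $(c',r',b)$.

There are no other changes of values and no other restrictions. This defines the \emph{wire register}. We call a rectangle over $\Lambda$ \emph{coherent} if it admits labelings by both the position register and the wire register.

\begin{lemma}\label{cross}
Let $\tau=(c,r,u)$.

\textup{(i)} Apart from the tile $(\ro P,\ro P)$, the active tiles of $\sigma(\tau)$ lie in the row $\ro G_r$ at the columns $\ro T,\ro L_1,\ro G_c,\ro L_2$, or in the column $\ro G_c$ at the rows $\ro T,\ro L_1,\ro G_r,\ro L_2$. Among these, $(\ro G_c,\ro G_r)$ is a gate, and it is the only one.

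\textup{(ii)} In any wire labeling of the part $I\times J$ of $\sigma(\tau)$, this gate restricts and transforms $(w,w')$ exactly as the position register does at $\tau$.

\textup{(iii)} Every pair $(w,w')$ admissible at $\tau$ occurs at this gate in a wire labeling of the row $\ro G_r$ and the column $\ro G_c$ such that $b=0$ and $b'=0$ at their ends.
\end{lemma}

\begin{proof}
An active tile has non-zero linear part, and both its signals lie in $\{\sg t,\sg l,\sg g\}$. So (i) follows from the two tables. In the row $\ro G_r$, the test at $\ro T$ forces $b=0$. The column $\ro L_1$ changes $b$ to $u$, and the column $\ro L_2$ changes it back to $0$. The same happens to $b'$ in the column $\ro G_c$. Hence $b=b'=u$ at the gate, whose linear part is $\langle c,r\rangle$. This gives (ii) and (iii).
\end{proof}

\subsection{Self-similarity}

\begin{lemma}\label{up}
If $\rho$ is a straight coherent rectangle, then so is $\sigma(\rho)$.
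\end{lemma}

\begin{proof}
The tiles $[\tau;x,y]$, where $\tau$ runs over the tiles of $\rho$, form a position labeling of $\sigma(\rho)$. We construct a wire labeling. On the rows and columns of role $\ro P$, copy the wire labeling of $\rho$. This is possible because their crossings are the tiles of $\rho$, while their other tiles are inactive.

For a row of $\rho$ with signal $r$, label the corresponding row $\ro G_r$ of $\sigma(\rho)$ as in Lemma~\ref{cross}(iii), taking for $w$ the position labels of $\rho$. Treat the columns likewise. On all other rows and columns use arbitrary constant values. By Lemma~\ref{cross}(i), no tile changes or restricts these values.
\end{proof}

The next lemma goes in the opposite direction and allows reflected tiles.

\begin{lemma}\label{down}
Let $k\geq1$, and let $\rho$ be a reduced coherent rectangle with at least $3M(k+1)$ rows and at least $3M(k+1)$ columns. Then there is a reduced coherent rectangle $\rho'$ with at least $k$ rows and at least $k$ columns, having the following property. To each column of $\rho'$ and each role corresponds a column of $\rho$, and likewise for rows. If a column and a row of $\rho'$ meet in $\tau$, then the corresponding columns and rows of $\rho$ meet in the tiles of $\sigma(\tau)$ with the same roles.
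\end{lemma}

\begin{proof}
Fix labelings of $\rho$ by both registers, and view the first one as a rectangle over $K$. All tiles of a column have the same coordinate $x$, the \emph{number} of this column. Consecutive columns of equal signs have consecutive numbers modulo $M$. Consecutive columns of opposite signs have equal numbers, and we call their common side a \emph{turn}.

If the color at a turn determined the adjacent tile of $K$, then the two columns of $\rho$ would cancel. So, by Lemma~\ref{side}, a turn can only be the left side of two columns numbered $0$ or $x_1$, or the right side of two columns numbered $x_{15}$ or $M-1$. Here left and right refer to the unreflected tiles.

A \emph{passage} is a sequence of consecutive columns of the same sign whose numbers run once through $I$. The columns with numbers in $I$ split into passages, except for possible incomplete pieces at the two ends of $\rho$. Between two consecutive passages, one of the following occurs.

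(A) There are no columns, and the passages meet at a turn.

(B) The columns run monotonically to the boundary of a block, that is, to a side whose color has first entry $0$. From there, with or without a turn, they run monotonically to the next passage.

A passage has fewer than $M$ columns, and a gap has fewer than $2M$. So there are at least $k$ passages of columns. Passages of rows are defined in the same way, and there are at least $k$ of them.

On the intersection of a passage of columns with a passage of rows, the data $c,r,u$ of the tiles of $K$ are constant. This intersection is therefore the part $I\times J$ of $\sigma(\tau)$, possibly reflected, where $\tau=(c,r,u)$. Let $\rho'$ be the array of these tiles $\tau$, with the signs of the passages.

Horizontally adjacent tiles of $\rho'$ match. In case (A), they have the same $r$ and $u$ and lie in columns of opposite signs. In case (B), the color at the boundary of the block records $r$ and the relevant side of $u$ for both tiles. Vertically adjacent tiles match for the same reason. So $\rho'$ is a rectangle with the required relation to $\rho$.

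Suppose that two columns of $\rho'$ cancel. Then the two columns of $\rho$ at the turn between the corresponding passages have the same tile in any row belonging to a passage. Hence they cancel, which is impossible. The same applies to rows, so $\rho'$ is reduced.

It remains to label $\rho'$. The columns and rows between passages have blank signals, so their tiles are inactive. By Lemma~\ref{cross}(i), the wire labels on the rows and columns of role $\ro P$ form a wire labeling of $\rho'$. Finally, for each row of $\rho'$ with signal $r$, take the components $w$ of the wire labels on the corresponding row $\ro G_r$ of $\rho$. For each column with signal $c$, take the components $w'$ on the corresponding column $\ro G_c$. These components change only at the gates. By Lemma~\ref{cross}(i) and (ii), they form a position labeling of $\rho'$.
\end{proof}

\section{The recognition problem}\label{recog}

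\subsection{The complex $X_\T$}
Let $\T$ be a non-empty finite set of Wang tiles, that is, of unit squares with colored sides. No determinism is assumed. A \emph{tiling} of a subset of $\ZZ^2$ assigns to each of its points an element of $\T$ so that adjacent sides have equal colors. By compactness, $\T$ tiles the plane if and only if it tiles all finite squares. Berger's theorem \cite{Be} states that no algorithm decides whether a given $\T$ tiles the plane.

Define a constant register over $\Lambda$ whose row values and column values are the elements of $\T$. It imposes conditions at three tiles only:
\begin{itemize}
\item[--] at $(\sg f,\sg f,s_{(0,0)})$, the column value equals the row value;
\item[--] at $(\sg f,\sg f,s_{(1,0)})$, the right side of the column value matches the left side of the row value;
\item[--] at $(\sg f,\sg f,s_{(0,1)})$, the top of the column value matches the bottom of the row value.
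\end{itemize}
Let $\E(\T)$ be the product of this register with the position register and the wire register. Set
$$X_\T=X(2\Lambda_{\E(\T)}).$$
This is a finite nonpositively curved square complex with one vertex. It is computable from $\T$, since the objects of Section~\ref{self} are finite and fixed.

\begin{theor}\label{main}
If $\T$ does not tile the plane, then $X_\T$ is virtually special. If $\T$ tiles the plane, then $\pi_1(X_\T)$ is not residually finite.
\end{theor}

\begin{proof}
Suppose first that $\T$ does not tile the square $\Omega=\{0,\dots,2^m-1\}^2$ for some $m$. We show that $\E(\T)$ is narrow. Otherwise, there is a labeled reduced rectangle $\rho$ so large that Lemma~\ref{down} can be applied $m+1$ times in succession.

Choose a column of the last rectangle obtained. Go back to $\rho$ through the corresponding columns of roles $\ro F,\ro D_{d_1},\dots,\ro D_{d_m}$, in this order. This gives a column $C_i$ of $\rho$ for every
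$$i=2^{m-1}d_1+2^{m-2}d_2+\dots+d_m\in\Omega.$$
Similarly, we obtain rows $R_j$ for $j\in\Omega$. All these columns and rows have signal $\sg f$. The tile $(\ro F,\ro F)$ of any block has linear part $s_{(0,0)}$. So, by \eqref{carry}, the column $C_i$ meets the row $R_j$ in the tile $(\sg f,\sg f,s_{j-i})$.

It follows that $C_i$ and $R_i$ carry the same Wang tile, and that these Wang tiles form a tiling of $\Omega$. This is a contradiction. Hence $\E(\T)$ is narrow, and so is the register defining the double in Example~\ref{exam}.2. By Theorem~\ref{special}, $X_\T$ is virtually special.

Suppose now that $\T$ has a tiling $\omega:\ZZ^2\to\T$. Let $\rho_0$ be the straight rectangle consisting of the image of one tile $[\tau;0,0]$ of $K$. Its signals are blank, and it is coherent. By Lemma~\ref{up}, all the rectangles $\rho_n=\sigma^n(\rho_0)$ are coherent.

We assign an \emph{index} in $\ZZ^2$ to every column of $\rho_n$ with signal $\sg f$, by induction on $n$. A column of role $\ro F$ gets the index $(0,0)$. Any other such column comes from a column of $\rho_{n-1}$ with signal $\sg f$ and some index $i$. It gets the index $i$ if its role is $\ro P$ or $\ro P'$, and $2i+d$ if its role is $\ro D_d$. Rows are indexed in the same way.

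By the first table of Section~\ref{roles}, formula \eqref{carry}, and induction, a column of index $i$ meets a row of index $j$ in a tile whose linear part is $0$ or $s_{j-i}$. Give each column or row of index $i$ the value $\omega(i)$, and give the others arbitrary values in $\T$. All three conditions above are satisfied. So $\rho_n$ has a labeling by $\E(\T)$.

We claim that $\rho_n$ has $n$ rows whose first gates lie in distinct columns, none of them in column $0$. This is vacuous for $n=0$. If a row of $\rho_{n-1}$ has its first gate in column $x\geq1$, then the corresponding row $\ro P$ of $\rho_n$ has its first gate in column $Mx+x_1\geq M$, by Lemma~\ref{cross}(i). On the other hand, a row of $\rho_{n-1}$ with signal $r$ gives a row $\ro G_r$ whose first gate lies in a column between $1$ and $M-1$. The claim follows by induction.

A row of tiles is determined by its bottom line and its leftmost color, and $\Lambda$ has finitely many colors. Therefore the number of distinct words on the horizontal lines of $\rho_n$ tends to infinity. The same is then true for the labeled rectangles over $\Lambda_{\E(\T)}$. By Theorem~\ref{nonrf}, $\pi_1(X_\T)$ is not residually finite.
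\end{proof}

\subsection{Applications}

\begin{corol}\label{undec}
For each of the following properties, there is no algorithm which, given a finite connected nonpositively curved square complex $X$, decides whether the property holds:

\textup{(i)} $X$ is virtually special;

\textup{(ii)} a subgroup of finite index in $\pi_1(X)$ embeds in a right-angled Artin group;

\textup{(iii)} $\pi_1(X)$ embeds in $GL_n(\ZZ)$ for some $n$;

\textup{(iv)} $\pi_1(X)$ is linear over some field;

\textup{(v)} $\pi_1(X)$ is residually finite.
\end{corol}

\begin{proof}
Each property implies the next one. For the first two implications see \cite{HW}; the last one is Malcev's theorem that finitely generated linear groups are residually finite. By Theorem~\ref{main}, each of the five properties holds for $X_\T$ if and only if $\T$ does not tile the plane. Now apply Berger's theorem.
\end{proof}

\begin{corol}
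There is no computable function $f$ such that every virtually special square complex with $n$ cells has a special cover of degree at most $f(n)$.
\end{corol}

\begin{proof}
One could otherwise decide virtual specialness by listing the covers of degree at most $f(n)$ and inspecting their hyperplanes.
\end{proof}

\subsection{Remarks}
1. The system $\Lambda$ and all the permutations in the position and wire registers are independent of $\T$. The set $\T$ enters only through a constant register, so $X_\T$ has $O(|\T|^2)$ squares.

2. The proof depends on the freedom to declare pairs inadmissible, so the tile systems defining $X_\T$ are not complete. Theorem~\ref{main} therefore does not settle the recognition problem within the smaller class of square complexes covered by a product of two trees.

\begin{thebibliography}{HuW}

\bibitem[Ag]{Ag} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves, and J. Manning, Doc. Math. 18 (2013), 1045--1087.

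\bibitem[Ben]{Ben} C. H. Bennett, \emph{Logical reversibility of computation}, IBM J. Res. Develop. 17 (1973), 525--532.

\bibitem[Be]{Be} R. Berger, \emph{The undecidability of the domino problem}, Mem. Amer. Math. Soc. 66 (1966).

\bibitem[BW1]{BW1} M. R. Bridson, H. Wilton, \emph{The triviality problem for profinite completions}, Invent. Math. 202 (2015), 839--874.

\bibitem[BW2]{BW2} M. R. Bridson, H. Wilton, \emph{On the recognition problem for virtually special cube complexes}, in: Geometric and cohomological group theory, London Math. Soc. Lecture Note Ser. 444, Cambridge Univ. Press, 2018.

\bibitem[BM]{BM} M. Burger, S. Mozes, \emph{Lattices in product of trees}, Publ. Math. IH\'ES 92 (2000), 151--194.

\bibitem[DRS]{DRS} B. Durand, A. Romashchenko, A. Shen, \emph{Fixed-point tile sets and their applications}, J. Comput. System Sci. 78 (2012), 731--764.

\bibitem[HW]{HW} F. Haglund, D. T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008), 1551--1620.

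\bibitem[HuW]{HuW} J. Huang, D. T. Wise, \emph{Virtual specialness of certain graphs of special cube complexes}, Math. Ann. 388 (2024).

\bibitem[KP]{KP} J. Kari, P. Papasoglu, \emph{Deterministic aperiodic tile sets}, Geom. Funct. Anal. 9 (1999), 353--369.

\bibitem[Le]{Le} F. Ledrappier, \emph{Un champ markovien peut \^etre d'entropie nulle et m\'elangeant}, C. R. Acad. Sci. Paris S\'er. A 287 (1978), 561--563.

\bibitem[Lu]{Lu} V. Lukkarila, \emph{The 4-way deterministic tiling problem is undecidable}, Theoret. Comput. Sci. 410 (2009), 1516--1533.

\bibitem[Ro]{Ro} R. M. Robinson, \emph{Undecidability and nonperiodicity for tilings of the plane}, Invent. Math. 12 (1971), 177--209.

\bibitem[SS]{SS} R. Skipper, B. Steinberg, \emph{Lamplighter groups, bireversible automata, and rational series over finite rings}, Groups Geom. Dyn. 14 (2020).

\bibitem[Tu]{Tu} V. Turaev, \emph{Dimer spaces and gliding systems}, arXiv preprint, November 2012.

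\bibitem[Wi]{Wi} D. T. Wise, \emph{Complete square complexes}, Comment. Math. Helv. 82 (2007), 683--724.

\end{thebibliography}

\end{document}
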